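# On the size and the cut-and-paste invariance of higher signatures for hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract:** If $\Gamma$ is Gromov-hyperbolic, we show that each higher signature of a closed oriented $2m$-manifold over $B\Gamma$ is bounded by a constant times its number of $m$-cells. Hence closed negatively curved manifolds of even dimension have positive Morse complexity, which answers a question of Gromov. It also follows, with no spectral hypothesis, that the even-degree higher signatures of $\Gamma$ are cut-and-paste invariant and extend to additive homotopy invariants of manifolds with boundary.

## 0. Introduction

The signature of a closed oriented manifold is homotopy invariant, is unchanged by cutting and pasting, and is bounded by the number of cells of middle dimension. The Novikov Conjecture asks that the higher signatures have the first of these properties. The other two fail for tori, and one would like to know for which groups they survive. In this paper we show that, in even dimensions, both hold for every Gromov-hyperbolic group.

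We first recall the definitions. Let $\Gamma$ be a discrete group and let $\tau\in H^k(\Gamma;\mathbb R)$. For a closed oriented smooth manifold $M$ and a map $\nu:M\to B\Gamma$, put
$$\operatorname{sign}_\tau(M,\nu)=\langle L(M)\cup\nu^*\tau,[M]\rangle .$$
This vanishes unless $\dim M\equiv k \pmod 4$. For hyperbolic $\Gamma$ it is an oriented-homotopy invariant, by Connes and Moscovici [CM]. We call $\operatorname{sign}_\tau$ *cut-and-paste invariant* if it takes the same value on $(A\cup_{\phi_1}B,\nu_1)$ and $(A\cup_{\phi_2}B,\nu_2)$ whenever $\nu_1|_A\simeq\nu_2|_A$ and $\nu_1|_B\simeq\nu_2|_B$.

Lott [L, Section 4.1] and Leichtnam, Lott and Piazza [LLP] asked which higher signatures have this property. For hyperbolic and virtually nilpotent groups, [LLP] proves that Lott's higher signatures of manifolds with boundary are homotopy invariant and additive. This requires a spectral gap in middle degree for the Laplacian on the $\Gamma$-cover of the boundary. An algebraic treatment under the same hypothesis, extending a construction of Weinberger [W], is in [LLK]. These results give cut-and-paste invariance only along hypersurfaces with such a gap.

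Gromov [G, §8½] raised a quantitative question. The *Morse complexity* of a rational homology class $\alpha$ is the infimum of $n/j$, where $j\alpha$ is represented by a closed manifold having a Morse function with $n$ critical points. Is it positive on the fundamental class of every even-dimensional negatively curved manifold?

Lower bounds have come from Lusztig's signatures with coefficients in flat indefinite bundles [Lu]. Extending examples of Gromov, Manin, Tshishiku and Weinberger [MTW] treat in this way the classes detected by invariant forms on locally symmetric spaces with discrete series. They list Gromov's question as open, along with the case of the other classes in those spaces.

Let $c_m(M)$ be the least number of $m$-cells in a finite CW complex homotopy equivalent to $M$. Our main result is the following.

**Theorem 0.1.** *Let $\Gamma$ be Gromov-hyperbolic and let $\tau\in H^k(\Gamma;\mathbb R)$. There is a constant $C$ such that for every closed oriented manifold $M$ of even dimension $2m$ and every $\nu:M\to B\Gamma$,*
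$$|\operatorname{sign}_\tau(M,\nu)|\le C\,c_m(M).\tag{0.1}$$

The group may have torsion or property (T), and need not be residually finite. The first consequence answers Gromov's question, and also the second question above for closed locally symmetric manifolds of rank one.

**Corollary 0.2.** *If $\Gamma$ is hyperbolic then every nonzero class in $H_{2m}(\Gamma;\mathbb Q)$ has positive Morse complexity. If $V$ is a closed connected oriented negatively curved $2m$-manifold, there is a $c>0$ such that whenever $M\to V$ has degree $j$, every Morse function on $M$ has at least $c|j|$ critical points of index $m$.*

Next, we obtain higher signatures for even-dimensional manifolds with arbitrary boundary.

**Corollary 0.3.** *Let $\Gamma$ and $\tau$ be as in Theorem 0.1 and let $m\ge1$. One can assign a real number $\sigma_\tau(M,\nu)$ to every compact oriented $2m$-manifold over $B\Gamma$ so that:*

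*(a) $\sigma_\tau=\operatorname{sign}_\tau$ on closed manifolds.*

*(b) $\sigma_\tau$ is invariant under oriented homotopy equivalences of pairs over $B\Gamma$, and changes sign with the orientation.*

*(c) $\sigma_\tau(A\cup B)=\sigma_\tau(A)+\sigma_\tau(B)$ when $A$ and $B$ are glued along any union of boundary components.*

*(d) $|\sigma_\tau(M,\nu)|\le C\,c(M)$, where $c(M)$ is the least number of cells of a CW pair homotopy equivalent to $(M,\partial M)$.*

This settles the question of [L] and [LLP] for hyperbolic groups.

**Corollary 0.4.** *Let $\Gamma$ be hyperbolic and let $0\ne\tau\in H^k(\Gamma;\mathbb R)$. Then $\operatorname{sign}_\tau$ is cut-and-paste invariant if and only if $k$ is even. In that case it vanishes on all mapping tori and all open books.*

**Corollary 0.5.** *Let $\Gamma$ be finitely generated and hyperbolic relative to virtually abelian subgroups $H_1,\dots,H_n$. Let $\tau$ have positive even degree. The following are equivalent: an inequality (0.1) holds; $\operatorname{sign}_\tau$ is cut-and-paste invariant; $\tau$ restricts to zero on each $H_i$.*

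The failure in odd degree was known; see [N], [LLK] and [MTW]. The function $\sigma_\tau$ comes from the Hahn–Banach theorem and is not canonical. We do not compare it with the eta-form expression of [LLP].

We now describe the proof. The signature class of $M$ is given by the spectral projections of a Hermitian matrix $h$ over $\mathbb C\Gamma$, of rank at most $2c_m(M)$. This matrix has a generalized inverse over $\mathbb C\Gamma$, but we know nothing about the size or support of its entries. We replace it by a congruent matrix $G$, of arbitrary size, which nearly minimizes a squared weighted norm minus $\log\det G$. There are then three steps.

1. Adding a generator gives an estimate for $G^{-1}$. From it we obtain a splitting $[\chi,G]=GA+BG$ for each function $\chi$ that is Lipschitz in a visual metric.
2. Adding a hyperbolic plane lowers the infimum by some amount $\Delta$. All of the operator norms involved are bounded in terms of $\Delta$.
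3. A trace identity shows that $G$ has little spectrum near zero, so the infimum is at most a constant times $\operatorname{rank}\cdot\log(2+\Delta)$. This forces $\Delta$ to be bounded after a number of stabilizations comparable to the rank.

The use of $\log\det$ is modeled on John's ellipsoid and the Kiefer–Wolfowitz theorem [KW]. Schatten-class commutators with Lipschitz functions on $\partial\Gamma$ occur in work of Emerson and Nica [EN]. Exponentially weighted $\ell^2$-spaces on hyperbolic groups also appear in recent work on the Atiyah conjecture [At], from which we use no results.

The paper is organized as follows. Section 1 contains the geometric estimates. In Section 2 we bound the pairing of $\tau$ with a projection by its off-diagonal blocks. In Section 3 we construct $G$, and in Sections 4 and 5 we study it. Section 6 proves the algebraic form of Theorem 0.1, and Section 7 deduces the topological statements.

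**Table of Contents:**

0. Introduction
1. Cutoffs on a hyperbolic group
2. Higher signatures of projections
3. An extremal problem for Hermitian matrices
4. Commutators with an extremal matrix
5. The small spectrum of an extremal matrix
6. The rank inequality
7. Proofs of Theorem 0.1 and Corollaries 0.2–0.5

## 1. Cutoffs on a hyperbolic group

In this section we fix notation and estimate commutators. Except in Corollary 0.5, $\Gamma$ is hyperbolic.

Let $|g|$ be a word length and put $d(a,b)=|ab^{-1}|$. Translation always means right translation. Let $\Sigma_j$ and $O_j$ be the sphere and ball of radius $j$ about $e$. Write $(a|b)_o$ for the Gromov product and $(a|b)=(a|b)_e$. Fix an integer $\delta\ge1$ with
$$(a|b)_o\ge\min\{(a|c)_o,(c|b)_o\}-\delta .\tag{1.1}$$
For small $\kappa>0$, the chain construction of [GH, Chapter 7, Proposition 10] gives a totally bounded metric $\varrho$ on $\Gamma$ with
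$$\tfrac12e^{-\kappa(a|b)}\le\varrho(a,b)\le e^{-\kappa(a|b)}\qquad(a\ne b).$$
Its translates $\varrho_g(a,b)=\varrho(ag^{-1},bg^{-1})$ satisfy $\varrho_g\le 2e^{\kappa d(g,g')}\varrho_{g'}$.

Two sets are *separated* if their $\varrho$-distance is positive. A *cutoff* is a real $\varrho$-Lipschitz function, normed by its supremum norm plus its Lipschitz constant. A *rectangle* is a set $U\times V\subset\Gamma^2$ on which $(a|b)$ is constant and at most $\delta+1$.

**Lemma 1.1.** *Let $D$ be a positive integer.*

*(a) The number of pairs $(a,b)$ with $(a|b)\le D$ and with prescribed values of $ab^{-1}$ and $|b|$ is bounded in terms of $D$. The same holds with $|a|$ in place of $|b|$.*

*(b) There is a finite partition of $\Gamma$ such that $\min\{(a|b),D\}$ is constant on the product of any two cells.*

*Proof.* (a) If $g=ab^{-1}$ then $(g|b^{-1})=|b|-(a|b)\ge|b|-D$. By (1.1), the possible points $b^{-1}$ lie within $2D+2\delta$ of each other.

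(b) Put $D'=D+3\delta+1$ and
$$\beta(a,b)=\max_{z\in O_{D'}}\tfrac12\big(|a|+|b|-d(a,z)-d(z,b)\big)\le(a|b).$$
If $(a|b)\le D+\delta$ then a geodesic from $a$ to $b$ meets $O_{D'}$, so equality holds. Otherwise, the point $z$ of length $D+\delta$ on a geodesic from $e$ to $a$ gives $\beta(a,b)\ge(z|b)\ge D$. Now partition $\Gamma$ according to the function $z\mapsto d(a,z)-|a|$ on $O_{D'}$. ∎

**Lemma 1.2.** *There are functions $\chi_g:\Gamma\to[0,1]$, uniformly Lipschitz for the respective metrics $\varrho_g$, such that*
$$\sum_{g\in\Sigma_j}\chi_g=1_{\{|a|\ge j\}},\qquad \chi_g(a)=0\ \text{ unless }\ (e|a)_g\le\delta .$$
*The function $\chi_g1_{\Sigma_{|g|}}$ is supported within $2\delta$ of $g$. If $|g'|=|g|+1$ and $\chi_g\chi_{g'}\ne0$ then $d(g,g')\le4\delta+1$.*

*Proof.* Put $Q_g=\{a:(e|a)_g=0\}$ and $\beta_g=\max\{0,1-2e^{\kappa\delta}\varrho_g(\cdot,Q_g)\}$. If $\beta_g(a)\ne0$ then (1.1) gives $(e|a)_g\le\delta$, that is, $(a|g)\ge|g|-\delta$. If moreover $|a|\le|g|$ then $d(a,g)\le2\delta$. If $\beta_g\beta_{g'}\ne0$ and $|g|\le|g'|\le|g|+1$ then (1.1) gives $d(g,g')\le4\delta+1$. For $g\in\Sigma_j$ put
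$$\chi_g=1_{\{|a|\ge j\}}\,\beta_g\Big/\max\Big\{1,\sum_{g'\in\Sigma_j}\beta_{g'}\Big\}.$$
The sum is at least $1$ where $|a|\ge j$, and only the terms with $g'$ near $g$ matter. The indicator changes the function only within $2\delta$ of $g$, where the points are uniformly $\varrho_g$-isolated. ∎

Matrices over $\mathbb C\Gamma$ act on $\ell^2(\Gamma)^n$ by left convolution, with kernel $G(a,b)=G(ab^{-1})$. We identify vectors with column matrices, and functions on $\Gamma$ with multiplication operators. For a translation-invariant operator $X$, put $\operatorname{tr}X=\operatorname{Tr}X(e,e)$. We write $\|\cdot\|$ for the norm of an operator or vector, $\|\cdot\|_r$ for Schatten norms, and $|\cdot|$ for the Hilbert–Schmidt norm of a scalar matrix. *Constants never depend on matrix sizes.*

Put $s=\kappa/8$ and
$$W(j)=e^{sj}(1+j)^{-2},\qquad E(j)=e^{2sj},\qquad \|G\|_W^2=\sum_gW(|g|)^2|G(g)|^2,$$
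and define $\|G\|_E$ similarly. We also regard $W$ and $E$ as functions of $|g|$. The rapid decay property [J2], [dlH] implies
$$\|G\|\le C\|G\|_E,\qquad\|GG'\|_W\le C\|G\|_E\|G'\|_E .\tag{1.2}$$
The polynomial factor in $W$ gives
$$W(i)W(j)\le4\,(1+\min\{i,j\})^{-2}\,W(i+j).\tag{1.3}$$
Hence $\sum_{i+j=l}W(i)^2W(j)^2\le CW(l)^2$. Also $\sum_{i+j=l}E(i)^2W(j)^2\le CE(l)^2$. By Lemma 1.1(a), for every rectangle $U\times V$,
$$\|1_UWGW1_V\|_2\le C\|G\|_W,\qquad\|1_UEGW1_V\|_2\le C\|G\|_E .\tag{1.4}$$

A *weight* $w$ on $\ell^2(\Gamma)^n$ multiplies each of the $n$ coordinates by either $W$ or $E$. Fix $q$ such that $|\Sigma_j|\le e^{q\kappa j/4}$ for all $j$.

**Lemma 1.3.** *Let $G$ be a square matrix over $\mathbb C\Gamma$ and let $w$ be a weight. Suppose that for all rectangles,*
$$\|1_UwGw1_V\|\le\lambda,\qquad\|1_UwGw1_V\|_2\le\lambda\sqrt N .\tag{1.5}$$
*For cutoffs $\chi_1,\dots,\chi_l$ of norm at most one, with $l\geq 1$, put*
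$$T_{\chi_1\dots\chi_l}=w\,[\chi_1,[\dots,[\chi_l,G]\dots]]\,w .$$
*Then $\|T_{\chi_1\dots\chi_l}\|_r\le C_l\lambda N^{1/r}$ for $\max\{2,q/l\}\le r\le\infty$.*

*Proof.* For $|a|\ge j$ choose $g_j(a)\in\Sigma_j$ on a geodesic from $e$ to $a$. Let $T_{j,g}$ be the part of the kernel on the pairs with $\lfloor(a|b)\rfloor=j$ and $g_j(a)=g$. For such pairs,
$$(a|g)=j,\qquad j-\delta\le(b|g)\le j,\qquad(a|b)=(a|b)_g+(b|g).$$
Subdivide by the value of $(b|g)$ and by a translate of the partition in Lemma 1.1(b), with $D=\delta+2$. This writes the set of pairs as a disjoint union of boundedly many $g$-translates of rectangles.

On each of them, $w(a)\le Ce^{2sj}w(ag^{-1})$ and $|\chi_i(a)-\chi_i(g)|\le Ce^{-\kappa j}$, and likewise for $b$. Write $\chi_i(a)-\chi_i(b)$ as $(\chi_i(a)-\chi_i(g))-(\chi_i(b)-\chi_i(g))$, and interpolate in (1.5). We obtain
$$\|T_{j,g}\|_r\le C_l\,e^{(\kappa/2-l\kappa)j}\lambda N^{1/r}.$$
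If $d(g,g')>4\delta$ then $T_{j,g}$ and $T_{j,g'}$ have disjoint rows and columns. Summing over $g\in\Sigma_j$ therefore costs a factor $C|\Sigma_j|^{1/r}\le Ce^{l\kappa j/4}$. The sum over $j$ converges. ∎

## 2. Higher signatures of projections

In this section we choose cocycles whose pairing with a projection can be estimated independently of its size.

Call $(a_0,\dots,a_k)$ *$D$-remote* if $(a_i|a_j)\ge D$ for all $i,j$, including $i=j$. Let $\mathcal L^k$ consist of the finite sums of products $\phi_0(a_0)\cdots\phi_k(a_k)$ of bounded real functions which vanish on all $D$-remote tuples for some $D$. With the simplicial coboundary, $\mathcal L^*$ is a complex of $\Gamma$-modules. For $\varphi\in\mathcal L^k$ put
$$\bar\varphi(a_0,\dots,a_k)=\sum_{g\in\Gamma}\varphi(a_0g,\dots,a_kg).$$
By Lemma 1.1(a), the number of nonzero terms grows at most linearly with the diameter of the tuple.

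**Lemma 2.1.** *Every class in $H^k(\Gamma;\mathbb R)$ is represented by a cocycle $\bar\varphi$ with $\varphi\in\mathcal L^k$ alternating.*

*Proof.* Choose $d_0\ge4\delta$ so that the Rips complex with parameter $d_0$ is contractible [GH, Chapter 4]. Call a tuple *short* if its diameter is at most $d_0$. Let $\mathcal Z^*\subset\mathcal L^*$ consist of the cochains vanishing on short tuples. Then $\mathcal L^*/\mathcal Z^*$ is the complex of finitely supported functions on short tuples.

We first show that $\mathcal Z^*$ is acyclic, by a version of Rips' contraction. Let $\varphi\in\mathcal Z^k$ be a cocycle vanishing on $D$-remote tuples, and take $n$ large. Put $\pi a=a$ if $|a|\le n$. Otherwise let $\pi a$ be the point of length $n-2\delta$ on a geodesic from $e$ to $a$. By (1.1),
$$d(\pi a,\pi b)\le\max\{d(a,b),4\delta\},$$
and $d(\pi a,\pi b)\le4\delta$ if $(a|b)>n$. Thus $\pi$ sends both short tuples and $(n+1)$-remote tuples to short tuples.

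The cochain $\varphi-\pi^*\varphi$ is the coboundary of the prism cochain
$$\psi_1(a_0,\dots,a_{k-1})=\sum_i\pm\varphi(a_0,\dots,a_i,\pi a_i,\dots,\pi a_{k-1}).$$
If the argument is short or $(n+1)$-remote, each tuple on the right is short or $D$-remote. Hence $\psi_1\in\mathcal Z^{k-1}$. By contractibility, $\varphi$ is the coboundary of some cochain $\psi_2$ that vanishes on short tuples. Since $\pi$ has finite image, $\pi^*\psi_2\in\mathcal Z^{k-1}$. So $\varphi$ is the coboundary of $\psi_1+\pi^*\psi_2$.

The oriented chains of the Rips complex form a finite projective resolution $F_*$ of $\mathbb R$ over $\mathbb R\Gamma$. Both maps in
$$F_*\otimes_\Gamma\mathcal L^*\to F_*\otimes_\Gamma(\mathcal L^*/\mathcal Z^*)\to(\mathcal L^*/\mathcal Z^*)_\Gamma$$
are quasi-isomorphisms, the second because $\mathcal L^*/\mathcal Z^*$ consists of free modules. The composite factors through the coinvariants $\mathcal L^*_\Gamma$. Hence $\mathcal L^*_\Gamma\to(\mathcal L^*/\mathcal Z^*)_\Gamma$ is onto in cohomology.

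Summation over $\Gamma$ identifies the target with the invariant cochains on short tuples. The homogeneous group cochains restrict quasi-isomorphically to these. Thus every class has a representative $\bar\varphi$, and we antisymmetrize $\varphi$. ∎

Let $\mathcal B^\infty\subset C_r^*(\Gamma)$ be the algebra of rapidly decreasing functions. We use the following results of [J1] and [CM, Sections 5 and 6].

- Matrices over $\mathcal B^\infty$ are closed under holomorphic functional calculus, and $K_0(\mathcal B^\infty)=K_0(C_r^*(\Gamma))$.
- An alternating group cocycle $\omega$ of even degree $k$ and polynomial growth defines a homomorphism on this group, by
$$[p]\mapsto\sum_{a_1,\dots,a_k}\omega(e,a_1,\dots,a_k)\operatorname{Tr}\big(p(e,a_1)p(a_1,a_2)\cdots p(a_k,e)\big).\tag{2.1}$$
- Its value on the index of the signature operator of $(M,\nu)$ is $\operatorname{sign}_{[\omega]}(M,\nu)$ times a nonzero constant. Up to a sign determined by $\dim M$, the constant depends only on $k$.

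For $\tau$ of even degree take $\omega=\bar\varphi$ from Lemma 2.1. Dividing (2.1) by the constant and taking the real part gives a homomorphism $\tau_*:K_0(C_r^*(\Gamma))\to\mathbb R$.

**Proposition 2.2.** *There are finitely many separated pairs $(U_i,V_i)$ such that every projection $p$ over $\mathcal B^\infty$ satisfies*
$$|\tau_*[p]|\le C\Big(\operatorname{tr}p+\sum_i\|1_{U_i}p1_{V_i}\|_2^2\Big).$$

*Proof.* By rapid decay, (2.1) unfolds to the absolutely convergent sum
$$\sum_{a_0,\dots,a_k}\varphi(a_0,\dots,a_k)\operatorname{Tr}\big(p(a_0,a_1)\cdots p(a_k,a_0)\big).$$
There is a $\rho>0$ such that, apart from finitely many constant tuples, every tuple in the support of $\varphi$ has $\varrho$-diameter at least $\rho$. The constant tuples contribute at most $C\operatorname{Tr}p(e,e)^{k+1}\le C\operatorname{tr}p$.

If $k>0$, partition $\Gamma$ into finitely many cells of $\varrho$-diameter at most $\rho/4k$. Going cyclically around a tuple of diameter at least $\rho$, one passes at least twice between separated cells. The rest of the sum is therefore a fixed finite sum of terms $\operatorname{Tr}(\phi_0p\,\phi_1p\cdots\phi_kp)$, in each of which two factors $p$ stand between separated cells. Estimate these two in Hilbert–Schmidt norm and the others in operator norm. ∎

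## 3. An extremal problem for Hermitian matrices

In this section we choose a good representative of a Hermitian form.

Call a Hermitian matrix $h$ over $\mathbb C\Gamma$ *regular* if $hh'h=h$ for some matrix $h'$ over $\mathbb C\Gamma$. Its range on $\ell^2$ is then that of the idempotent $hh'$, so is closed. Hence its positive and negative spectral projections $p_\pm(h)$ have entries in $\mathcal B^\infty$. Put
$$\operatorname{rk}h=\operatorname{tr}(p_++p_-),\qquad\operatorname{sign}h=[p_+]-[p_-]\in K_0(C_r^*(\Gamma)),\qquad\log\det h=\operatorname{tr}\log|h|,$$
where the logarithm is taken on the range.

Let $P$ be the range projection of $h$ and let $\Psi$ be right invertible over $C_r^*(\Gamma)$. Then $y=P\Psi\Psi^*P$ is invertible on the range of $P$. Polar decomposition identifies $\Psi^*h\Psi$, on its range, with $y^{1/2}hy^{1/2}$. The path $y^thy^t$ shows that the rank and sign are unchanged. Multiplicativity of the Fuglede–Kadison determinant [FK] gives
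$$\log\det(\Psi^*h\Psi)=\log\det h+\log\det y.\tag{3.1}$$

Let $\mathcal C(h)$ be the set of all $\Phi^*h\Phi$, where $\Phi$ is right invertible over $\mathbb C\Gamma$ and has any number of columns. These matrices are regular. With $\mathsf H=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, define
$$\mathcal F(G)=\tfrac12\|G\|_W^2-\log\det G,\qquad\Lambda(h)=\inf_{\mathcal C(h)}\mathcal F,\qquad\Delta(h)=\max\{0,\Lambda(h)-\Lambda(h\oplus\mathsf H)\}.$$
Since $\operatorname{tr}G^2\le C\|G\|_W^2$, the spectral theorem gives
$$\Lambda(h)\ge-C\operatorname{rk}h.\tag{3.2}$$
Fix a regular $h$ and a number $N\ge\max\{1,\operatorname{rk}h\}$.

**Lemma 3.1.** *Let $G\in\mathcal C(h)$ satisfy $\mathcal F(G)\le\Lambda(h)+1$. Then $\|G\|_W^2\le CN$, and for every rectangle,*
$$\|1_UWGW1_V\|^2\le C(1+\Delta(h)).$$

*Proof.* The inequality $\mathcal F(G)\le\mathcal F(G/2)+1$ gives $\frac38\|G\|_W^2\le N\log2+1$.

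Let $(a|b)=r$ on $U\times V$. Take a unit vector $v$ supported in $V\cap\Sigma_j$, and put
$$u=1_UGv,\qquad\gamma^2=\sum_{a\in U}W(|a|+j-2r)^2|u(a)|^2.$$
We claim that $\gamma^2\le C(1+\Delta(h))$. We may assume $\gamma\ge1$.

The matrix $uv^*$ has coefficients $\sum_{ab^{-1}=g}u(a)v(b)^*$. Hence $\langle G,uv^*\rangle_W=\gamma^2$, while $\|uv^*\|_W\le C\gamma$ by Lemma 1.1(a). So for a constant $\mu>0$, the matrix $G_1=G-\mu(uv^*+vu^*)$ satisfies
$$\tfrac12\|G_1\|_W^2\le\tfrac12\|G\|_W^2-\mu\gamma^2.$$
By (1.3), $\|u\|_W\|v\|_W\le C\gamma$. Put $\eta_1=1/\|v\|_W$, $\eta_2=\|v\|_W/\gamma$ and
$$\Psi=\begin{pmatrix}1&0&0\\u^*&\eta_1&0\\v^*&0&\eta_2\end{pmatrix},\qquad
G'=\Psi^*(G\oplus-\mu\mathsf H)\Psi=\begin{pmatrix}G_1&-\mu\eta_1v&-\mu\eta_2u\\-\mu\eta_1v^*&0&-\mu/\gamma\\-\mu\eta_2u^*&-\mu/\gamma&0\end{pmatrix}.$$
Then $G'\in\mathcal C(h\oplus\mathsf H)$, and its blocks other than $G_1$ have bounded $W$-norm.

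Let $Q$ be the range projection of $G\oplus\mathsf H$. We have $Q\Psi\Psi^*Q\ge(Q\Psi Q)(Q\Psi Q)^*$, and the triangular matrix $Q\Psi Q$ has determinant $1/\gamma$. By (3.1), $\log\det G'\ge\log\det G-2\log\gamma-C$. Thus
$$\Lambda(h\oplus\mathsf H)\le\mathcal F(G')\le\Lambda(h)-\mu\gamma^2+2\log\gamma+C,$$
which proves the claim.

By the claim and (1.3), the part of $1_UWGW1_V$ with $|a|\ge|b|=j$ has norm at most $C(1+j)^{-2}(1+\Delta(h))^{1/2}$. Sum over $j$. The part with $|a|<|b|$ is treated by taking adjoints. ∎

We write $G^{-1}$ for the inverse of $G$ on its range, extended by zero.

**Proposition 3.2.** *There are a matrix $G\in\mathcal C(h)$ and a weight $w$ such that:*

*(a) $\|G\|_W^2\le CN$.*

*(b) The bounds (1.5) hold with $\lambda=C(2+\Delta(h))^{1/2}$.*

*(c) $\|G^{-1}u\|\le2\|wu\|$ for every $u$ in the range of $G$.*

*Here $C\geq 1$ depends only on $\Gamma$.*

*Proof.* Let $h$ have size $n$. For $\epsilon>0$ and any matrix $\Phi$ over $\mathbb C\Gamma$ with $n$ rows, put
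$$G=(\epsilon1_n,\Phi)^*\,h\,(\epsilon1_n,\Phi)\in\mathcal C(h),\qquad\mathcal F_\epsilon(\Phi)=\mathcal F(G)+\|\epsilon h\Phi\|_E^2.$$
If $\Phi$ is right invertible then $\mathcal F_\epsilon(\Phi)\to\mathcal F(\Phi^*h\Phi)$ as $\epsilon\to0$, by (3.1). Fix $\epsilon$ so small that $\inf\mathcal F_\epsilon\le\Lambda(h)+\frac12$ and that $\|1_UE\epsilon^2hE1_V\|_2\le1$ for all rectangles. Choose $\Phi$ with $\mathcal F_\epsilon(\Phi)\le\inf\mathcal F_\epsilon+\eta$, where $0<\eta\le\frac12$ is specified below. Let $w$ be $E$ on the first $n$ coordinates and $W$ on the others.

Since $\mathcal F(G)\ge\Lambda(h)$, we have both $\mathcal F(G)\le\Lambda(h)+1$ and $\|\epsilon h\Phi\|_E\le1$. Now (a) and (b) follow from Lemma 3.1 and (1.4), applied block by block.

For (c), let $\psi\in(\mathbb C\Gamma)^n$ and put
$$u=(\epsilon1_n,\Phi)^*h\psi,\qquad u_0=\epsilon h\psi,\qquad x=G^{-1}u=P\binom{\psi/\epsilon}{0},$$
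where $P$ is the range projection of $G$. Adjoining the column $t\psi$ to $\Phi$ replaces $G$ by
$$\begin{pmatrix}G&tu\\tu^*&t^2\psi^*h\psi\end{pmatrix}=(1,tx)^*\,G\,(1,tx).$$
By (3.1) and the choice of $\Phi$,
$$\operatorname{tr}\log(1+t^2x^*x)\le t^2\|u\|_W^2+t^2\|u_0\|_E^2+\tfrac12t^4\|\psi^*h\psi\|_W^2+\eta .\tag{3.3}$$
By (1.2) and continuity, this holds whenever $\|\psi\|_E<\infty$.

Now let $u$ be any vector in the range of $G$ with $\|wu\|=1$, and let $u_0$ consist of its first $n$ coordinates. Then $u$ arises from $\psi=\epsilon^{-1}h'u_0$, and $\|\psi\|_E\le C(h,\epsilon)$. This is where we need $h'$ to have entries in $\mathbb C\Gamma$.

By (1.2), the operator norm of the column $x$ and $\|\psi^*h\psi\|_W$ are bounded in terms of $h$ and $\epsilon$, independently of $\Phi$. So (3.3) gives
$$\|G^{-1}u\|^2=\operatorname{tr}x^*x\le2+C(h,\epsilon)t^2+\eta/t^2 .$$
Choosing first $t$ and then $\eta$, both before $\Phi$, makes this at most $4$. ∎

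## 4. Commutators with an extremal matrix

In this section we show that the operators built from $G$ are Hilbert–Schmidt between separated sets.

Fix $G$, $w$ and $\lambda$ as in Proposition 3.2. We write $X\lesssim Y$ for $X\le C\lambda^CY$, where $C$ is independent of $h$, $G$, $N$ and the parameter $t$ below.

Let $P$ be the range projection of $G$ and put $\iota=w^{-1}$, a bounded diagonal operator. Let $\Pi$ be the orthogonal projection onto $\ker(P^\perp\iota)$. For a cutoff $\chi$ and real $t\ne0$, put
$$R=G^{-1}\iota\Pi,\qquad A_\chi=RT_\chi\iota,\qquad B_\chi=\iota\Pi^\perp T_\chi R^*,\qquad F_t=G(G-it)^{-1}.$$
By Proposition 3.2(c), $\|R\|\le2$. Also $R=PR=R\Pi$ and $GR=\iota\Pi$. If $u$ is in the range of $G$ and $\|wu\|<\infty$ then $Rwu=G^{-1}u$.

**Lemma 4.1.** *We have*
$$[\chi,G]=GA_\chi+B_\chi G,\tag{4.1}$$
$$[\chi,F_t]=F_tA_\chi(1-F_t)+(1-F_t)B_\chi F_t,\qquad[\chi,P]=A_\chi P^\perp+P^\perp B_\chi,\tag{4.2}$$
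$$\Pi^\perp\chi\Pi=\Pi^\perp T_\chi\iota R,\qquad[\chi,R]=[\chi,P]R-RT_\chi\iota R+R[\chi,\Pi].\tag{4.3}$$

*Proof.* We have $P^\perp\iota T_\chi\iota P^\perp=P^\perp[\chi,G]P^\perp=0$, and the range of $\iota P^\perp$ is dense in that of $\Pi^\perp$. Hence $\Pi^\perp T_\chi\Pi^\perp=0$, so
$$[\chi,G]=\iota\Pi T_\chi\iota+\iota\Pi^\perp T_\chi\Pi\iota .$$
As $\iota\Pi=GR$ and $\Pi\iota=R^*G$, this is (4.1). The resolvent identity gives the first formula in (4.2), and $t\to0$ gives the second.

Next, $\iota(\chi\Pi-T_\chi\iota R)=\chi GR-[\chi,G]R=G\chi R$. Thus $\chi\Pi-T_\chi\iota R$ maps into the range of $\Pi$, and applying $R$ to it gives $P\chi R$. These two facts yield (4.3). ∎

An index $g\in\Gamma$, as in $R_g$ or $T^g_\chi$, denotes the same construction with the translated weight $w_g(a)=w(ag^{-1})$. A *word* is a finite product of factors of the following kinds:

- $P$, $F_t$, and diagonal operators of bounded norm;
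- $\Pi_z$, $R_z$, $R_z^*$ and $T^z_{\chi_1\dots\chi_l}$, where $|z|\le4\delta+1$.

Constants may depend on the length of a word and on the number and norms of its cutoffs.

**Lemma 4.2.** *If $Z$ is a word and $U,V$ are separated, then $\|Z\|\lesssim1$ and $\|1_UZ1_V\|_2\lesssim\sqrt N$.*

*Proof.* The first bound follows from Lemma 1.3. Take a cutoff $\chi$ equal to $1$ on $U$ and $0$ on $V$. For every $l$, we have $1_UZ1_V=1_U\operatorname{ad}_\chi^l(Z)1_V$.

Note that $[\chi,\Pi]=\Pi^\perp\chi\Pi-(\Pi^\perp\chi\Pi)^*$. By Lemma 4.1, each application of $\operatorname{ad}_\chi$ turns a word into a linear combination of words whose $T$-factors contain one more cutoff in total. Take $l\ge q/2$. Consider a resulting word whose $T$-factors contain $l_1,l_2,\dots$ cutoffs, with sum $l'\ge l$. Apply Lemma 1.3 with the exponents $r_i=2l'/l_i\ge\max\{2,q/l_i\}$. Since $\sum1/r_i=1/2$, Hölder's inequality finishes the proof. ∎

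**Lemma 4.3.** *Let $(\phi_o)_{o\in\Gamma}$ be a bounded family of cutoffs with $\phi_o(a)=0$ whenever $(a|o)>\delta$. Let $Z=PZ$ and $Z'=Z'P$ be words, and let $|z|\le4\delta+1$. Then*
$$\sum_{o\in\Gamma}\big|\operatorname{Tr}(1_oZ\,T^z_{\phi_o}Z'1_o)\big|\lesssim N.$$

*Proof.* As $\|1_oP\|_2^2\le N$, each term is $\lesssim N$. So we may discard those with $|o|\le\delta$. For the others, $\phi_o$ vanishes on the open $\varrho$-ball about $o$ of radius $3\rho=\frac12e^{-\kappa\delta}$. By total boundedness, it suffices to sum over a set $V$ of $\varrho$-diameter at most $\rho$.

Put $U=\{a:\varrho(a,V)\ge2\rho\}$ and let $\theta$ be the indicator of $\{a:\varrho(a,V)\ge\rho\}$. For $o\in V$, the function $\phi_o$ is supported in $U$. With $J=1_Uw_zGw_z(1-\theta)$, it follows that
$$T^z_{\phi_o}=\theta\,T^z_{\phi_o}\theta+\theta\phi_oJ-J^*\phi_o\theta .$$
We have $J=1_UT^z_\chi(1-\theta)$ for a suitable cutoff $\chi$. By Lemma 4.2, the operators $J$, $1_VZ\theta$ and $\theta Z'1_V$ have Hilbert–Schmidt norm $\lesssim\sqrt N$. Apply to each of the three terms the Cauchy–Schwarz inequality
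$$\sum_{o\in V}|\operatorname{Tr}(1_oXY_oX'1_o)|\le\|1_VX\|_2\,\|X'1_V\|_2\,\sup_o\|Y_o\|.\tag{4.4}$$
This proves the lemma. ∎

## 5. The small spectrum of an extremal matrix

In this section we bound the spectral density of $G$ near zero. For $t>0$ put $f_t=t^2P(G^2+t^2)^{-1}$.

**Proposition 5.1.** $\operatorname{tr}f_t\lesssim Nt$.

*Proof.* Put $\hat\chi^g=P\chi+A^g_\chi=P\chi+R_gw_g[\chi,G]$. This is linear in $\chi$, and equals $P$ for $\chi=1$. If $\chi$ has finite support then $R_gw_gG\chi=P\chi$, so
$$\hat\chi^g=R_gw_g\chi\,G.\tag{5.1}$$
For any cutoff $\chi$, apply $R_gw_g$ to (4.1) centered at $g'$. Since $R_gw_gGA^{g'}_\chi=A^{g'}_\chi$, we obtain
$$\hat\chi^g-\hat\chi^{g'}=R_gw_gB^{g'}_\chi\,G.\tag{5.2}$$

For $g\in\Sigma_j$ and $g'\in\Sigma_{j+1}$, the functions of Lemma 1.2 satisfy
$$\chi_g=\chi_g1_{\Sigma_j}+\sum_{g'}\chi_g\chi_{g'},\qquad\chi_{g'}=\sum_g\chi_g\chi_{g'}.$$
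By (5.1) and (5.2),
$$\sum_{g\in\Sigma_j}\hat\chi_g^g-\sum_{g'\in\Sigma_{j+1}}\hat\chi_{g'}^{g'}=\sum_{g\in\Sigma_j}Z_gG,\qquad Z_g=R_gw_g\Big(\chi_g1_{\Sigma_j}+\sum_{g'\in\Sigma_{j+1}}B^{g'}_{\chi_g\chi_{g'}}\Big).$$
Since $\chi_e=1$, summation gives
$$P=\sum_{|g|<j}Z_gG+P1_{\{|a|\ge j\}}+\sum_{g\in\Sigma_j}A^g_{\chi_g}.$$
Now $f_t=(1-F_t)(1-F_{-t})P$, and $Gf_t=tY$ with $Y=(F_t-F_{-t})P/2i$. Both $f_t$ and $Y$ are linear combinations of words ending in $P$. Multiplying by $f_t$ and taking the trace at $e$, we find
$$\operatorname{tr}f_t=t\sum_{|g|<j}\operatorname{Tr}(1_eZ_gY1_e)+\operatorname{Tr}(1_eP1_{\{|a|\ge j\}}f_t1_e)+\sum_{g\in\Sigma_j}\operatorname{Tr}(1_eA^g_{\chi_g}f_t1_e).\tag{5.3}$$
The middle term tends to zero as $j\to\infty$.

Translate each term indexed by $g$ so that $g$ moves to $e$ and $e$ moves to $o=g^{-1}$. The $\chi_g$ become a family as in Lemma 4.3. That lemma shows that $\sum_{g\in\Gamma}|\operatorname{Tr}(1_eA^g_{\chi_g}f_t1_e)|$ is finite. Hence the last term of (5.3) also tends to zero.

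It remains to show that $\sum_g|\operatorname{Tr}(1_eZ_gY1_e)|\lesssim N$. In $Z_g$, only points $g'=zg$ with $|z|\le4\delta+1$ occur. For fixed $z$, the corresponding terms become
$$\operatorname{Tr}\big(1_o\,R\,(w\iota_z)\Pi_z^\perp\,T^z_{\phi_o}\,R_z^*Y\,1_o\big),$$
to which Lemma 4.3 applies.

The remaining terms become $\operatorname{Tr}(1_oRw\phi'_oY1_o)$, where $|\phi'_o|\le1$ and $\phi'_o$ is supported in $O=O_{2\delta}$. By (4.4), they contribute at most $C\|R1_O\|_2\|1_OY\|_2$. Both $\|1_OY\|_2$ and $\|1_OR\|_2$ are at most $2\|1_OP\|_2\le C\sqrt N$. Since $O$ is separated from its complement, Lemma 4.2 then gives $\|R1_O\|_2\lesssim\sqrt N$. ∎

**Corollary 5.2.** $\Lambda(h)\le CN\log(2+\Delta(h))$.

*Proof.* The spectral projection of $|G|$ on $(0,t]$ is at most $2f_t$, and its trace is at most $N$. Hence
$$\Lambda(h)\le\mathcal F(G)\le CN+N\int_0^1\min\{1,C\lambda^Ct\}\,\frac{dt}t\le CN(1+\log\lambda).\qquad∎$$

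## 6. The rank inequality

In this section we estimate the spectral projections of $G$ and then remove the dependence on $\lambda$.

**Proposition 6.1.** *If $U,V$ are separated then $\|1_Up_\pm(G)1_V\|_2\lesssim\sqrt N$.*

*Proof.* Let $9\rho$ be the $\varrho$-distance from $U$ to $V$. For $Y\in\{U,V\}$ let $Y_i$ be its $i\rho$-neighborhood. Take a cutoff $\chi$ equal to $1$ on $U_3$ and $0$ on $V_3$, and drop it from the notation $A,B,T$. Then $A=Q\iota$ with $Q=RT$, and $B^*=Q\iota$ with $Q=-RT\Pi^\perp$.

Since $T1_{Y_2}=1_{Y_3^c}T1_{Y_2}$, Lemma 4.2 gives $\|T1_{Y_2}\|_2\lesssim\sqrt N$. It also gives $\|1_{Y_2^c}\Pi^\perp1_{Y_1}\|_2\lesssim\sqrt N$. So for both choices of $Q$,
$$\|Q1_{Y_1}\|_2\lesssim\sqrt N.\tag{6.1}$$

Let $X$ be an invariant operator with $\|X\|\le1$ and $\operatorname{tr}X^*X\le\epsilon N$, where $0<\epsilon\le1$. By Lemma 1.1(a),
$$\|\iota1_{Y_1^c}X1_Y\|_2^2\le C\sum_iW(i)^{-2}\operatorname{tr}X^*X\le C\epsilon N.$$
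Split $Y_1$ into its parts inside and outside $O_j$, and use (6.1) on the latter. This gives
$$\|Q\iota X1_Y\|_2\lesssim\big(|O_j|^{1/2}\epsilon^{1/2}+e^{-sj/2}\big)\sqrt N .$$
Take $j$ to be the integer part of a small multiple of $\log(1/\epsilon)$. For some $\alpha>0$ depending only on $\Gamma$, we obtain
$$\|AX1_V\|_2+\|1_UXB\|_2\lesssim\epsilon^\alpha\sqrt N.\tag{6.2}$$

Put $F^0_t=P$ for $|t|<1$ and $F_t^0=0$ for $|t|\ge1$, and let $X_t=F_t-F^0_t$. Then $\|X_t\|\le1$ and $\operatorname{tr}X_t^*X_t\le N$. Propositions 5.1 and 3.2(a) give $\operatorname{tr}X_t^*X_t\lesssim N\min\{|t|,|t|^{-1}\}$. We have
$$p_+-p_-=\frac1{\pi i}\int_0^\infty(F_t-F_{-t})\,\frac{dt}t ,$$
and by (4.2),
$$1_UF_t1_V=1_U\big(F_tA(1-F_t^0)+(1-F_t^0)BF_t-F_tAX_t-X_tBF_t\big)1_V.$$
By (6.2), the last two terms are integrable in Hilbert–Schmidt norm, with integral $\lesssim\sqrt N$.

In the first two terms, $F_t^0$ is constant on $(0,1)$ and on $(1,\infty)$. Over either interval, the integral of $(F_t-F_{-t})\,dt/t$ has operator norm at most $\pi$. So these terms are bounded using (6.1), and (6.2) with $X=P$. Finally, $p_++p_-=P$ is covered by Lemma 4.2. ∎

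**Theorem 6.2.** *For each $\tau$ of even degree there is a constant $C$ such that every regular Hermitian matrix $h$ over $\mathbb C\Gamma$ satisfies*
$$|\tau_*(\operatorname{sign}h)|\le C\operatorname{rk}h.$$

*Proof.* Let $N=\max\{1,\lceil\operatorname{rk}h\rceil\}$ and put $h_i=h\oplus\mathsf H^{\oplus i}$ for $0\le i\le N$. These matrices have the same sign as $h$ and rank at most $3N$. By Propositions 2.2 and 6.1,
$$|\tau_*(\operatorname{sign}h)|\le C(2+\Delta(h_i))^CN\qquad\text{for each }i.\tag{6.3}$$
By (3.2) and Corollary 5.2, there are constants $C_1,C_2$ such that $b_i=\Lambda(h_i)/N+C_1$ satisfies
$$2\le b_i\le C_2\log(2+\Delta(h_i)).$$
Choose $\Delta_0>0$ such that $\Delta\ge C_2^2\log^2(2+\Delta)$ for all $\Delta\ge\Delta_0$. Suppose that $\Delta(h_i)\ge\Delta_0$ for all $i<N$. Then
$$N(b_i-b_{i+1})=\Delta(h_i)\ge b_i^2\ge b_ib_{i+1},$$
so $1/b_{i+1}\ge1/b_i+1/N$. This gives $1/b_N>1$, a contradiction.

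Thus some $\Delta(h_i)<\Delta_0$, and (6.3) gives the bound $CN$. Applying this bound to large direct sums of copies of $h$ replaces $N$ by $\operatorname{rk}h$. ∎

## 7. Proofs of Theorem 0.1 and Corollaries 0.2–0.5

**Proof of Theorem 0.1:** We may assume that $k$ is even. Let $X$ be any finite oriented Poincaré complex of dimension $2m$ over $B\Gamma$, with $c_m(X)$ cells of dimension $m$. Let $(C_*,\partial)$ be its cellular complex over $\mathbb C\Gamma$ and let $\phi$ be its symmetrized duality map. Up to signs and a power of $i$, the middle differential of the mapping cone of $\phi$ is a Hermitian matrix
$$h=\begin{pmatrix}\phi&\partial\\\partial^*&0\end{pmatrix}:C^m\oplus C_{m+1}\to C_m\oplus C^{m+1}.$$
The cone is contractible, so $h$ is regular. The zero block gives $\operatorname{rk}h\le2c_m(X)$.

By Ranicki's instant surgery formula [R, Proposition 4.3], the nonsingular form induced by $h$ modulo its kernel represents the symmetric signature of $X$ in the projective $L$-group of $\mathbb C\Gamma$. Hence $\operatorname{sign}h$ is the image of the symmetric signature in $K_0(C_r^*(\Gamma))$. It is invariant under homotopy equivalence and Poincaré bordism over $B\Gamma$. For a smooth manifold it is the index of the signature operator [KM].

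Put $S(X)=\pm\tau_*(\operatorname{sign}h)$, with the sign chosen as in Section 2 so that $S=\operatorname{sign}_\tau$ on $2m$-manifolds. Theorem 6.2 gives
$$|S(X)|\le C\,c_m(X),\tag{7.1}$$
which contains (0.1). ∎

**Proof of Corollary 0.2:** If $\tau$ has degree $2m$ then $\operatorname{sign}_\tau(M,\nu)=\langle\tau,\nu_*[M]\rangle$. A Morse function on $M$ has at least $c_m(M)$ critical points of index $m$. Choose $\tau$ pairing nontrivially with the given class and apply Theorem 0.1. For the second statement, $V$ is aspherical and $\pi_1(V)$ is hyperbolic. ∎

**Proof of Corollary 0.3:** If $k$ is odd, take $\sigma_\tau=0$. Otherwise we work with Poincaré pairs over $B\Gamma$. For three pairs with the same boundary, the usual bordism (compare [LLK, Section 1]) gives
$$S(A\cup-B)+S(B\cup-B')=S(A\cup-B').\tag{7.2}$$
In particular $S$ vanishes on doubles.

We first show that $S$ vanishes on a mapping torus $T\to B\Gamma$ of an oriented self-equivalence of a closed manifold $F$. We use cyclic covers, as in [MTW]. Cut $T$ along $F$ and let $Y_j$ be $j$ copies of the result laid end to end, with $Y_0=F\times[0,1]$. Then $Y_j\cup-Y_{j-1}\simeq T$ over $B\Gamma$, so (7.2) gives $S(Y_j\cup-Y_0)=jS(T)$. But $Y_j\cup-Y_0$ is again a mapping torus of $F$, so $c_m(Y_j\cup-Y_0)$ is bounded independently of $j$. By (7.1), $S(T)=0$.

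Call a compact manifold $M$ *closable* if its boundary components can be paired off by orientation-reversing homotopy equivalences over $B\Gamma$. Attaching the mapping cylinders gives a Poincaré complex $\widehat M$ with $c_m(\widehat M)\le c(M)$. By (7.2), two choices change $S(\widehat M)$ by the value of $S$ on a union of mapping tori. Thus $S(M):=S(\widehat M)$ is well defined. It is additive under disjoint union, and $|S(M)|\le C\,c(M)$.

Consider the rational vector space with basis the connected compact oriented $2m$-manifolds over $B\Gamma$. Give it the $\ell^1$-norm with weights $c(M)$. By additivity, $S$ extends linearly to the span of the closable manifolds.

To see that this extension is bounded, let $M=M_1\sqcup Q$ and $M'=M_1'\sqcup Q$ be closable, where $M_1$ and $M_1'$ have no common component. Counting boundary components of each oriented homotopy type shows that $M_1\sqcup-M_1'$ is closable. Since $S(Q\sqcup-Q)=0$,
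$$|S(M)-S(M')|=|S(M_1\sqcup-M_1')|\le C\big(c(M_1)+c(M_1')\big).$$
The Hahn–Banach theorem now gives a real-valued linear extension $\sigma_\tau$ satisfying (a) and (d).

If $M\simeq M'$ as oriented pairs over $B\Gamma$, then $M\sqcup-M'$ closes up to a double, up to homotopy equivalence. So does $A\sqcup B\sqcup-(A\cup B)$. This proves (b) and (c). ∎

**Proof of Corollary 0.4:** For even $k$, cut-and-paste invariance follows from Corollary 0.3(a)–(c).

Let $M$ be an open book, possibly with empty binding. Let $A$ and $B$ be the unions of the pages with angles in $[0,\pi]$ and in $[\pi,2\pi]$. Reflection of the angle is a diffeomorphism $A\to B$ that is homotopic in $M$ to the inclusion of $A$. So $(M,\nu)$ is cut-and-paste equivalent to the double of $(A,\nu|_A)$, which bounds over $B\Gamma$. Thus, for any group, a cut-and-paste invariant higher signature vanishes on open books and mapping tori.

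If $k$ is odd, Thom's theorem gives a closed oriented $k$-manifold $M_0$ over $B\Gamma$ on which $\tau$ is nonzero. Then $\operatorname{sign}_\tau(M_0\times\mathbb CP^4)\ne0$. This manifold is an open book, as is every closed manifold of odd dimension at least seven [La]. ∎

**Proof of Corollary 0.5:** Choose sufficiently deep normal subgroups $N_i\subset H_i$ of finite index. The quotient $\bar\Gamma$ of $\Gamma$ by their normal closure is hyperbolic [O]. The algebraic excision theorem of [PS] says that the quotient map induces an isomorphism
$$H^*(\bar\Gamma,\{H_i/N_i\};\mathbb R)\cong H^*(\Gamma,\{H_i\};\mathbb R).$$
If $\tau$ vanishes on each $H_i$, it comes from a relative class and hence from $H^k(\bar\Gamma;\mathbb R)$. Theorem 0.1 and Corollary 0.4 then apply.

Otherwise, by transfer, $\tau$ is nonzero on a free abelian subgroup of some $H_i$. Hence it is nonzero on some map $T^k\to B\Gamma$. The torus has self-maps of arbitrarily large degree, which contradicts (0.1). It is also a mapping torus, which contradicts cut-and-paste invariance. ∎
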